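# The One-Dimensional KPZ Equation: an Exact Joint Law for Solutions Driven by the Same Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, for every $t>0$, the joint law of arbitrarily many solutions of the KPZ equation driven by one noise. They start from the narrow wedge, the half-Brownian profile and its iterates, and each is measured against arbitrarily many test profiles of the same kind. The joint Laplace transform is an absolutely convergent series of explicit integrals. These series determine the law of the two-parameter KPZ sheet, with an error bound. For large $t$ we obtain the limiting joint law and show that its correction of order $t^{-1/3}$ is a shift by integer multiples of Euler's constant.

---

The equation of Kardar, Parisi, and Zhang [1] is the basic continuum model of a growing interface. In one dimension and in suitable units it reads

$$\partial_t h=\tfrac12(\partial_y h)^2+\tfrac12\partial_y^2h+\eta, \tag{1}$$

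with $\eta$ space-time white noise. By definition $h=\log Z$, where $Z$ solves the Itô equation $\partial_tZ=\frac12\partial_y^2Z+\eta Z$. Let $Z_t(x,y)$ be the solution started from a unit mass at $x$. Its logarithm is called the KPZ sheet. It encodes the solutions of (1) for all initial conditions at once.

Sasamoto and Spohn [2], and independently the authors of [3,4], found the law of $Z_t(0,0)$ for all $t$. It approaches the Tracy-Widom law, and the leading correction is a shift of order $t^{-1/3}$ [2]. One-point formulas followed for half-Brownian, stationary and flat profiles [5], some by replica methods, and for the spiked profiles of Borodin, Corwin, and Ferrari [6].

Much less is known about joint laws. The two-point formula of [7] rests on a factorization assumption, and those of [8] concern lattice models. For the sheet there are moment formulas [9], but the moments grow too fast for the usual uniqueness criteria. The sheet has a shift invariance [10], converges to the Airy sheet [11,12], and can be represented through the KPZ line ensemble [11,13]. These results give no formula for its distribution at finite time.

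We obtain such a formula for a family of matrix elements of $Z_t$ that is large enough to determine its whole law.

***Exact solution.***—Fix $\theta>0$ and an integer $m\ge0$. Let $B_1,\dots,B_m$ be independent Brownian motions with drift $-\theta$. Put $p_0=\delta_0$. For $i\geq1$ let $p_i$ be the measure on $(0,\infty)$ with density

$$p_i(x)=\int_{0=x_i<\dots<x_0=x}\exp\Big[\sum_{l=1}^i\big(B_l(x_{l-1})-B_l(x_l)\big)\Big]dx_1\cdots dx_{i-1}.$$

Thus $p_0$ is the narrow wedge, $p_1=e^{B_1}$ is half-Brownian, and the others are spiked profiles as in [6]. Let $(q_j)$ be an independent copy of $(p_i)$, with both families independent of $\eta$. Our observables are

$$M_{ij}=\iint p_i(dx)\,Z_t(x,-y)\,q_j(dy),\qquad 0\le i,j\le m. \tag{2}$$

In particular $\log M_{i0}$ is the height at the origin of the solution started from $p_i$.

Fix $u_{ij}\ge0$ with $u_{mm}>0$. For variables $g_{\ell,d}$, with $1\le\ell\le n$ and $|d|\le m$, set

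$$c_{ij}=\sum_{1\le \ell_i\le\ell_{i-1}\le\dots\le\ell_{-j}\le n}\ \prod_{d=-j}^{i}g_{\ell_d,d}.$$

These polynomials are linear in the $g_{\ell,0}$. Define $A_\ell\geq u_{mm}$ by

$$\sum_{i,j=0}^m u_{m-i,m-j}\,c_{ij}=\sum_{\ell=1}^n g_{\ell,0}A_\ell .$$

Let the $g_{\ell,d}$, $d\ne0$, be independent gamma variables of shape $a_{\ell,d}=w_\ell-z_{\ell-d}$, where $z_k=-\theta$ for $k\notin\{1,\dots,n\}$. Put

$$\Phi_n(z,w)=\mathbb E\prod_{\ell=1}^nA_\ell^{\,z_\ell-w_\ell}. \tag{3}$$

For a complex shape $a$ the average means

$$\mathbb E_af=\frac1{\Gamma(a+p)}\int_0^\infty g^{a+p-1}e^{-g}\,(1-\partial_g)^pf\,dg, \tag{4}$$

with any integer $p\geq0$ such that $\mathrm{Re}\,a+p>0$. Integration by parts shows that $p$ is immaterial. Shape zero means $g=0$. Finally, let

$$G(z)=e^{tz^3/6-tz/24}\,\Gamma(z+\theta)^{-2m}.$$

**Theorem 1.** *For every $t>0$ and $0<\delta<\min(\theta,\frac18)$,*

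$$\mathbb E\,e^{-\sum u_{ij}M_{ij}}=1+\sum_{n\ge1}\frac1{n!}\int\det\Big[\frac1{z_k-w_l}\Big]_{k,l=1}^n\Phi_n(z,w)\prod_{k=1}^n\frac{\pi}{\sin\pi(w_k-z_k)}\frac{G(z_k)}{G(w_k)}\frac{dz_k\,dw_k}{(2\pi \mathrm i)^2}, \tag{5}$$

*where $z_k\in\delta+\mathrm i\mathbb R$ and $w_k\in-\delta+\mathrm i\mathbb R$, oriented upwards. The integrals converge absolutely, and the $n$-th term is at most $(C/n)^n$ in modulus.*

On these contours $p=1$ suffices in (4). For $m=0$ one has $\Phi_n=u_{00}^{\sum(z_k-w_k)}$, and (5) is the Fredholm determinant for the narrow wedge law of [2,3]. For $m=1$,

$$A_\ell=u_{11}+u_{01}S_\ell+u_{10}S'_\ell+u_{00}S_\ell S'_\ell,\qquad S_\ell=\sum_{k\le\ell}g_{k,1},\quad S_\ell'=\sum_{k\ge\ell}g_{k,-1}.$$

A matrix $u$ of rank one probes a single solution. In (5) the rank is arbitrary, which gives access to the sheet.

**Corollary.** *Let $\mu$ be a finite measure with compact support in $[0,\infty)^2$, and let $\kappa=\theta-\frac12\geq1$. Put*

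$$u_{ij}=\kappa^{i+j}\mu\{(x,y):\lfloor\kappa x\rfloor=i,\ \lfloor\kappa y\rfloor=j\}.$$

*Choose $m$ to cover all indices that occur, and add $\kappa^{2m-1}$ to $u_{mm}$. Then the series (5) differs from*

$$\mathbb E\exp\Big[-\iint Z_t(x,-y)\,\mu(dx,dy)\Big]$$

*by at most $C(t,\mu)\,\theta^{-1/4}$.*

The quadrant is no restriction, because $Z_t$ divided by the heat kernel is stationary under separate translations of its two arguments [14].

We prove Theorem 1 in steps (i)–(iv) and the corollary in step (v). In (i)–(iv) constants may depend on $t,m,\theta,\delta,u$. We write

$$R_\ell=2+|z_\ell|+|w_\ell|,\qquad \Lambda=\sum_\ell R_\ell .$$

***(i) The gamma array.***—Consider $\nu\ge 2m$ *levels* with labels $w_\ell$ and $\nu$ *steps* with labels $z_k$. Attach $g_{\ell,d}$ to the crossing of level $\ell$ with step $\ell-d$, and set it to zero if that step does not exist. We call $d$ the offset. Let $\Theta(z,w)$ be the average (3) for this square array. Then $\Phi_n$ is $\Theta$ for the array in which $m$ labels $-\theta$ are added at both ends of both lists. We set $\Phi_0=1$.

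**Lemma 1.** *$\Phi_n$ and $\Theta$ are entire, and $|\Phi_n|\le\Lambda^{C\Lambda}\le\prod_\ell(nR_\ell)^{CR_\ell}$, with $C$ independent of $n$.*

*Proof.* Only $2mn$ variables occur, and each label enters at most $2m$ shapes. Take $p=\lceil|a|\rceil+1$ in (4), so that the total number of derivatives is at most $C\Lambda$.

Let $\sigma=n+\sum g_{\ell,d}$. On the polydisc of radius $c\sigma^{-2m}$ about a nonnegative point $g$, we have $\mathrm{Re}\,A_\ell\ge u_{mm}/2$ and $|A_\ell|\le C\sigma^{2m}$. Cauchy's estimate bounds the differentiated integrand by $(C\Lambda\sigma)^{C\Lambda}$.

Since $|\Gamma(x+\mathrm iy)|\ge\Gamma(x)e^{-\pi|y|/2}$ for $x\ge1$, the modulus of the product measure is at most $e^{C\Lambda}$ times a product of gamma laws. Under these laws $\sigma-n$ is gamma with shape at most $C\Lambda$, and its moments give the first bound. The second is convexity of $x\log x$. The same estimates show that the integrals are holomorphic in the labels. ∎

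**Lemma 2.** *If $w_{\ell_0}=z_{k_0}$ and $m<\ell_0\le\nu-m$, then deleting level $\ell_0$ and step $k_0$ does not change $\Theta$. Consequently $\Phi_n$ is symmetric in $z$ and in $w$, and it reduces to $\Phi_{n-1}$ when a $z$ equals a $w$.*

*Proof.* The case $m=0$ is clear. By Lemma 1 we may take real labels with all shapes positive, except for the zero at $(\ell_0,k_0)$. Attach independent gamma variables to all $\nu^2$ crossings. Integrating out those of offset zero shows that

$$\Theta=\mathbb E\exp\Big[c_{00}-\sum u_{m-i,m-j}c_{ij}\Big]. \tag{6}$$

It therefore suffices to show that the deletion preserves the law of $(c_{ij})_{i,j\le m}$.

Index matrices by half-integers and let $x_d(g)=1+gE_{d+1/2,\,d-1/2}$, where the $E$'s are matrix units. Then $c_{ij}$ is the entry $(i+\frac12,-j-\frac12)$ of

$$\prod_{k=1}^\nu\prod_{\ell=1}^\nu x_{\ell-k}(g_{\ell,\ell-k}),$$

with indices increasing from left to right. This product is a wiring diagram. Level $\ell$ enters at height $\ell-\frac12$ and descends, and step $k$ enters at height $\frac12-k$ and ascends. Each shape is the label of the descending wire minus that of the ascending wire.

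We use Lusztig's braid move

$$x_d(a)\,x_{d\pm1}(b)\,x_d(c)=x_{d\pm1}\Big(\frac{bc}{a+c}\Big)x_d(a+c)\,x_{d\pm1}\Big(\frac{ab}{a+c}\Big).$$

By the beta-gamma algebra, it maps independent gamma variables of shapes $(s,s+s',s')$ to independent ones of shapes $(s',s+s',s)$; see [15]. A wire can thus be pushed across a crossing without changing the matrix or the rule for the shapes.

The factor at $(\ell_0,k_0)$ is the identity. Erase this crossing and reconnect its two wires, which have the same label. Push the upper wire across the rectangle $\{\ell>\ell_0,\ k<k_0\}$, one crossing at a time. Push the lower wire across $\{\ell<\ell_0,\ k>k_0\}$.

The result is the product for the reduced array, with extra factors on both sides. Those on the left have offsets $\ge\ell_0\ge m+1$ or $\le-1$, so they leave the rows $\frac12,\dots,m+\frac12$ unchanged. Those on the right have offsets $\ge1$ or $\le\ell_0-1-\nu\le-m-1$, so they leave the columns $-\frac12,\dots,-m-\frac12$ unchanged. This proves the first claim.

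To move a step in $\Phi_n$, insert a new step at the desired place and a new level, both with its label. Then delete the old step together with the new level. Levels are moved in the same way. ∎

**Lemma 3.** *If $z_\ell=w_\ell+k$ with an integer $k\ge1$, then $\Phi_n$ is a polynomial in $w_\ell$ of degree at most $2mk$.*

*Proof.* By Lemma 2 the pair splits into $k$ pairs of difference one. So assume $w_1=\omega$ and $z_1=\omega+1$. By Lemma 1 we may take all $2mn$ shapes positive.

Write $A_\ell=\sum u_{m-i,m-j}\,\phi_\ell^i\chi_\ell^j$, where $\phi$ contains the positive offsets and $\chi$ the negative ones:

$$\phi^i_\ell=\sum_{\ell_i\le\dots\le\ell_1\le\ell}\ \prod_{d=1}^ig_{\ell_d,d}.$$

Among the negative offsets, only the $g_{1,d}$ have shapes depending on $\omega$. They occur only in $A_1$, each linearly, and their average is a polynomial in $\omega$ of degree at most $m$.

It remains to treat $\mathbb E[\phi_1^if]$, where $f$ is a function of $\phi_2,\dots,\phi_n$. The variables $g_{1,1},\dots,g_{1,m}$ have shape $\beta=\omega+\theta$. Let $\mathbb E^{(i)}$ be the average in which the first $i$ of these shapes are raised by one. Then $\mathbb E[\phi^i_1f]=\beta^i\,\mathbb E^{(i)}f$.

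For $e>i$ we have $\partial\phi_\ell^e/\partial g_{1,i+1}=g_{1,i+2}\cdots g_{1,e}\,\phi_\ell^i$. Hence (4) gives

$$\mathbb E^{(i)}f=\mathbb E^{(i+1)}f-\sum_{e=i+1}^m\beta^{e-i-1}\,\mathbb E^{(e)}\sum_{\ell\ge2}\phi_\ell^i\frac{\partial f}{\partial\phi_\ell^e}.$$

By iteration, $\mathbb E[\phi_1^if]$ is a polynomial in $\beta$ of degree at most $m$. Its coefficients are $\mathbb E^{(m)}$-averages of functions of $\phi_2,\dots,\phi_n$.

Under $\mathbb E^{(m)}$ the first level has the label $\omega+1$ of the first step. Set $g_{1,0}=0$ and push the upper wire, as in Lemma 2, across the rectangle formed by the levels $2,\dots,n$ and the steps $1-m,\dots,0$. This changes only variables of positive offset, and it preserves $c_{i0}=\sum_{\ell\ge2}g_{\ell,0}\phi_\ell^i$ for all values of the $g_{\ell,0}$. It therefore expresses $\phi_2,\dots,\phi_n$ through variables whose shapes do not involve $\omega$. So the coefficients do not depend on $\omega$. ∎

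Call a pair with $z_\ell-w_\ell=k_\ell\in\{1,2,\dots\}$ a *string*. A polynomial of degree $D$ is bounded by $\max(1,|w|)^D$ times its maximum on the unit disc. Lemmas 1 and 3 therefore give

$$|\Phi_n|\le\prod_{\text{strings}}(nR_\ell)^{Ck_\ell}\prod_{\text{other pairs}}(nR_\ell)^{CR_\ell}. \tag{7}$$

***(ii) The Brownian polymer.***—Let $\rho=\sqrt{N/t}$, $\tau=t\rho$ and $\nu=N+2m$. Consider the O'Connell-Yor polymer in $\nu$ independent Brownian motions with drifts $\alpha_1,\dots,\alpha_\nu$. The first $m$ and the last $m$ drifts equal $-\theta$, and the others equal $-\rho-\frac12$. Let $b_{kl}$ be the partition function from level $k$ at time $0$ to level $l$ at time $\tau$.

Cutting the paths where they enter and leave the $N$ middle levels gives

$$M^N_{ij}:=\rho^Nb_{m+1-i,\,m+N+j}=\iint p_i(dx)\,Z^N(x,-y)\,q_j(dy). \tag{8}$$

Here $Z^N(x,y)$ is $\rho^N$ times the partition function across the middle levels during $[x,\tau+y]$, and it vanishes if this interval is empty.

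The triangular matrix $b$ is determined by its pattern $X=(X_{k,r})_{r\le k\le\nu}$. By definition $X_{k,1}+\dots+X_{k,r}$ is the logarithm of the minor with rows $1,\dots,r$ and columns $k-r+1,\dots,k$. Let

$$\mathcal F_\alpha(X)=\sum_k\alpha_k\Big(\sum_rX_{k,r}-\sum_rX_{k-1,r}\Big)-\sum_{r\le k<\nu}\big(e^{X_{k,r}-X_{k+1,r}}+e^{X_{k+1,r+1}-X_{k,r}}\big).$$

The Whittaker function $\psi_\alpha(X_\nu)$ is the integral of $e^{\mathcal F_\alpha}$ over all rows but the last. O'Connell's theorem [16, Thm. 3.1], with time reversed on $[0,\tau]$, states that $X$ has density

$$e^{\mathcal F_\alpha(X)}\int\psi_{-z}(X_\nu)\,e^{\frac\tau2\sum(z_k^2-\alpha_k^2)}s(z)\,dz,\qquad s(z)=\frac{1}{(2\pi\mathrm i)^\nu\nu!}\prod_{k\ne l}\Gamma(z_k-z_l)^{-1}. \tag{9}$$

The common vertical line of integration may be moved to the left of all $\alpha_\ell$.

We compare this with the square array with level labels $\alpha$ and real step labels $z_k<\min\alpha$. Let $D_k$ be upper bidiagonal, with the variables of step $k$ on the diagonal and ones above it. Put $\tilde b=D_1\cdots D_\nu$. Expanding the product gives $\tilde b_{1+i,\nu-j}=c_{ij}$.

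Up to alternating signs, $\tilde b^{-1}$ is the matrix of lattice polymer partition functions with weights $1/g$, as in [17]. By Jacobi's formula for complementary minors, the two patterns are related by $X_{k,r}\mapsto-X_{k,k+1-r}$. The law of the polymer pattern is given in [18, Cor. 3.3]. After this reflection, that result says that the pattern of $\tilde b$ has density

$$\prod_{\ell,k}\Gamma(\alpha_\ell-z_k)^{-1}\,\exp(-e^{X_{\nu,1}})\,\psi_{-z}(X_\nu)\,e^{\mathcal F_\alpha(X)}.$$

Since $e^{X_{\nu,1}}=c_{00}$, formula (6) yields

$$\int e^{-\sum u_{m-i,m-j}b_{1+i,\nu-j}}\,\psi_{-z}(X_\nu)\,e^{\mathcal F_\alpha(X)}dX=\Theta(z,\alpha)\prod_{\ell,k}\Gamma(\alpha_\ell-z_k).$$

The bound $|\psi_{-z}|\le\psi_{-\mathrm{Re}\,z}$ extends this identity to complex $z$ and allows us to use Fubini's theorem with (9). Moreover $\Theta(z,\alpha)=\Phi_\nu(z,\alpha)$, by $2m$ applications of Lemma 2. Replacing $u$ by $\rho^Nu$, we find that $\mathbb E\,e^{-\sum u_{ij}M_{ij}^N}$ equals

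$$L_N=\int\rho^{N\sum(z_k-\alpha_k)}\,e^{\frac\tau2\sum(z_k^2-\alpha_k^2)}\,\Phi_\nu(z,\alpha)\prod_{\ell,k}\Gamma(\alpha_\ell-z_k)\,s(z)\,dz. \tag{10}$$

***(iii) From the integral to a series.***—When $\Phi$ is a product over pairs, such integrals are Fredholm determinants [19], with contours as in [6]. We show that the properties from (i) suffice for the same expansion. Put

$$G_N(z)=\rho^{Nz}e^{\tau z^2/2}\prod_{\ell=1}^\nu\Gamma(z-\alpha_\ell)^{-1},\qquad\mathcal W=\{-\delta-y^2/2\rho+\mathrm iy:\ y\in\mathbb R\}.$$

For $w\in\mathcal W$ define a contour $\mathcal Z_w$ as follows. Take the line $\mathrm{Re}\,z=\delta$ if its distance from $w+\mathbb Z$ is at least $\delta/2$, and the line $\mathrm{Re}\,z=2\delta$ otherwise. Add small clockwise circles around the points $w+k$, $k\ge1$, to the left of that line. We always evaluate the circles by residues, which produces strings.

Let $T_n^N$ be the $n$-th term of (5), with $G_N$ in place of $G$, $w_k\in\mathcal W$ and $z_k\in\mathcal Z_{w_k}$. We claim that, for large $N$,

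$$L_N=1+\sum_{n\ge1}T^N_n. \tag{11}$$

Regard $\alpha$ as a free parameter in (10) and in $G_N$. The bounds in (iv) do not use (11), and they persist if the $\alpha_\ell$ move by at most $N^{-2}$. Both sides are therefore continuous, and we may assume that the $\alpha_\ell$ are distinct modulo $\mathbb Z$. The zeros $\alpha_\ell-k$, $k\ge0$, of $G_N$ are then simple.

For a finite set $S$ of zeros put

$$J_S=\int_{\mathrm{Re}\,z_p=p+1/2}\det\Big[\frac1{z_p-p'}\Big]_{p,p'\in S}\Phi_{|S|}(z,S)\prod_{p\in S}\frac\pi{\sin\pi(p-z_p)}\frac{G_N(z_p)}{G_N'(p)}\frac{dz_p}{2\pi\mathrm i},$$

with $J_\emptyset=1$. Note that $G_N(z)/(z-p')$ is entire. The rational and trigonometric Cauchy determinants give

$$\det\Big[\frac1{z_k-\alpha_l}\Big]\det\Big[\frac\pi{\sin\pi(\alpha_l-z_k)}\Big]=\frac{\prod_{k,l}\Gamma(\alpha_l-z_k)\Gamma(z_k-\alpha_l)}{\prod_{k\ne l}\Gamma(z_k-z_l)\Gamma(\alpha_k-\alpha_l)}.$$

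Insert this in (10) and expand the second determinant. By symmetry in $z$, $L_N$ is the integral $J_{\{\alpha_1,\dots,\alpha_\nu\}}$ taken on the lines $\mathrm{Re}\,z_p=p-\frac12$. Moving such a line one unit to the right crosses only the pole $z_p=p$. By Lemma 2 its contribution removes $p$, with coefficient $+1$. Thus

$$L_N=\sum_{S\subset\{\alpha_1,\dots,\alpha_\nu\}}J_S. \tag{12}$$

The other sets of zeros cancel. Suppose that $p>p'$ are consecutive elements of $S$ in one class modulo $\mathbb Z$. Move $z_{p'}$ onto the line of $z_p$, where the integral vanishes by antisymmetry. The only pole crossed is $z_{p'}=p$. Its residue and Lemma 2 give $J_S=-J_{S\setminus\{p\}}$.

Hence $J_S=(-1)^{|S\setminus S'|}J_{S'}$, where $S'$ consists of the lowest elements $\alpha_\ell-k_\ell$ of the classes that occur. In $J_{S'}$ the lines can be moved to $\alpha_\ell+\frac12$, and Lemma 1 gives $|J_{S'}|\le C_Ne^{-c\sum k_\ell^2}$. There are $2^{\sum k_\ell}$ sets $S$ for each $S'$, so $\sum_SJ_S$ converges absolutely. Their signs sum to zero unless all $k_\ell=0$. We may therefore extend (12) to all finite sets of zeros.

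It remains to show that $T_n^N=\sum_{|S|=n}J_S$. Keep $n$ and $N$ fixed and translate all $n$ contours $\mathcal W$ to the left simultaneously. The points $z_k$ stay to the right of the moving contour, so only zeros of $G_N$ are crossed. Two variables at the same zero give a vanishing determinant.

Consider a pair with $\mathrm{Re}\,w=-l$ and $l$ large. Here $w$ is either a zero, or lies on a translate of $\mathcal W$ at a fixed distance from the zeros. The line in $\mathcal Z_w$ contributes $O(e^{-cl^2})$. Since

$$G_N(z+1)/G_N(z)=\mathrm{const}\cdot e^{\tau z}\prod_\ell(z-\alpha_\ell)^{-1},$$

a string of length $k\le l+1$ contributes $O(e^{-ckl})$. Both bounds absorb (7) and the entries of the determinant. So the terms with a variable on the moving contour tend to zero. What remains is $\sum_{|S|=n}J_S$, which proves (11).

***(iv) The continuum limit.***—Write $G_N(z)=\mathrm{const}\cdot e^{f_N(z)}\Gamma(z+\theta)^{-2m}$ with $f_N(0)=0$. Stirling's formula gives $f_N(z)\to tz^3/6-tz/24$ locally uniformly. In the region between $\mathcal W$ and $\mathrm{Re}\,z=2\delta$ it also gives

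$$f_N'(z)=NH'(z/\rho)+O(1),\qquad H'(\zeta)=\zeta-\log(1+\zeta).$$

For $z/\rho=x+\mathrm iy$ in this region,

$$e^{2x}(1+y^2/2)\le(1+x)^2+y^2+O(\rho^{-2}).$$

This is clear for $x>0$, where $x=O(1/\rho)$. If $x\le-\frac14$ and $|y|\ge1$, the left side is at most $y^2$. In the remaining cases $x^2\le y^2/2+O(\rho^{-2})$, and one uses $e^{2x}\le1+2x+2x^2$. Therefore

$$\mathrm{Re}\,f_N'(z)\le C-\tfrac N2\log\big(1+(\mathrm{Im}\,z)^2/2\rho^2\big). \tag{13}$$

For $y\ge0$ we also have

$$\tfrac d{dy}\mathrm{Re}\,H(\mathrm iy)=\arctan y-y,\qquad\tfrac d{dy}\mathrm{Re}\,H(\mathrm iy-y^2/2)\ge y^3/6.$$

The second bound follows from $|1+\zeta|\ge1$ and $\arg(1+\zeta)\ge\arctan y$ on this parabola. Integrate along these two curves, and then horizontally by (13). For $w\in\mathcal W$ and $z$ on either line this gives, uniformly in large $N$,

$$|G_N(z)/G_N(w)|\le Ce^{-cR^2}. \tag{14}$$

Strings occur only if $(\mathrm{Im}\,w)^2\ge\rho$, and then $R\le C(\mathrm{Im}\,w)^2$. So for any fixed $K$ and all large $N$, (13) gives

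$$|G_N(w+k)/G_N(w)|\le R^{-Kk}. \tag{15}$$

Hadamard's inequality would not compensate the growth in (7), so we use the repulsion in the Cauchy determinant. Let $r=n^{1/8}$. Call a pair *near* if $R\le r$, and *far* otherwise. Every $z_k$ lies at least $2\delta$ to the right of $\mathcal W$, whence $|z_k-w_l|\ge c/R_l$.

Split the near $w$'s into $O(r^2)$ groups of diameter at most $c/2r$. In each group replace the columns of the determinant by divided differences. A group of $s$ columns then contributes at most $(r/c)^s\,2^{-s(s-1)/2}$. With $p$ near pairs we obtain

$$\Big|\det\Big[\frac1{z_k-w_l}\Big]\Big|\le n!\,(Cr)^p\,e^{-cp^2/r^2}\prod_{\text{far}}CR_l .$$

The other bounds, (7), (14) and (15), factorize over the pairs. A near pair integrates to at most $(2n)^{Cr}$. A far pair has $n<R^8$ and integrates to at most $C/n$, once $K$ is large. Hence

$$|T_n^N|\le\sum_{p=0}^n\binom np(2n)^{Cpr}e^{-cp^2/r^2}\Big(\frac Cn\Big)^{n-p}\le\Big(\frac {C'}n\Big)^ne^{C'r^4\log^2(2n)}\le\Big(\frac{C''}n\Big)^n, \tag{16}$$

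uniformly in large $N$. The same estimate applies to (5). At fixed $\mathrm{Im}\,w$ the strings disappear as $N\to\infty$, and the contours become those of (5). By dominated convergence, $L_N$ tends to the right side of (5).

It remains to show that $M^N\to M$ in law. The mean of $Z^N(x,y)$ is the gamma density of shape $N$ and rate $\rho$ at $\tau+y-x$. It is uniformly bounded and tends to the heat kernel. With this normalization, the finite-dimensional distributions of $Z^N$ converge to those of $Z_t$; see [20] and [11, Sec. 1.5].

Condition on the measures $p_i,q_j$, which are finite because $\theta>0$. Convergence of the means makes $Z^N$ uniformly integrable under $\mathbb P\otimes p_i\otimes q_j$. The integrals (8) are thus approximated in $L^1$, uniformly in $N$, by averages over finitely many independently sampled points. These averages converge jointly in law. This proves Theorem 1. ∎

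***(v) The sheet.***—Let $i=\lfloor\kappa x\rfloor$ and $j=\lfloor\kappa y\rfloor$, with $x,y$ bounded. The mean of $\kappa^ip_i$ is the gamma law of shape $i$ and rate $\kappa$. Its mean distance from $x$ is $O(\kappa^{-1/2})$.

The total mass of $\kappa^ip_i$ has mean one and second moment $\mathbb Ee^{I}$. Here $I$ is the time that two independent Poisson walks of rate $\kappa$ spend together on the first $i$ levels. Each meeting lasts an exponential time of rate $2\kappa$. The number of meetings is at most the number $V$ of visits to zero of a simple random walk in $2i$ steps. Since $V/\sqrt i$ has uniform exponential tails,

$$\mathbb Ee^I\le\mathbb E(1-1/2\kappa)^{-V}=1+O(\kappa^{-1/2}).$$

The Itô isometry gives the standard bound $\|Z_t(x,y)-Z_t(x',y')\|_2\le C(|x-x'|+|y-y'|)^{1/2}$. By the independence of $p$, $q$ and $Z_t$, we conclude that

$$\mathbb E\,\big|\kappa^{i+j}M_{ij}-Z_t(x,-y)\big|\le C\kappa^{-1/4}.$$

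Integrate against $\mu$. The term added to $u_{mm}$ contributes $O(1/\kappa)$ in mean, and the corollary follows. ∎

***Universal properties.***—Let $\gamma_t=(t/2)^{1/3}$ and $\theta=\theta_0/\gamma_t$ with $\theta_0>0$ fixed, so that the profiles extend over the KPZ length $t^{2/3}$. With Euler's constant $\gamma_{\rm E}=0.577\ldots$, define the amplitudes $\xi_{ij}$ by

$$\log M_{ij}=-\frac t{24}+(i+j-1)\gamma_{\rm E}+\gamma_t\,\xi_{ij}. \tag{17}$$

For real $r=(r_{ij})$, let $F(r)$ be the series (5) with $0<\delta<\theta_0$ and with two replacements. First, the sine and $G$ factors of each pair become

$$\frac{e^{(z^3-w^3)/3}}{w-z}\Big(\frac{z+\theta_0}{w+\theta_0}\Big)^{2m}. \tag{18}$$

Second, $\Phi_n$ becomes $\Phi_n^\infty=\mathbb Ef_0(Y)$, where $f_0=\exp\sum_\ell(z_\ell-w_\ell)\hat A_\ell$. One obtains $\hat A_\ell$ from $A_\ell$ by replacing $(+,\times)$ with $(\max,+)$, $u_{ij}$ with $-r_{ij}$, and $g_{\ell,d}$ with $Y_{\ell,d}$. The $-Y_{\ell,d}$ are independent exponential variables of rates $a_{\ell,d}$.

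For a complex rate the average means $\mathcal T_af(0)$, where

$$\mathcal T_af(v)=\int_0^Bae^{-ax}f(v-x)\,dx+e^{-aB}f(-\infty).$$

For $f=f_0$ this is independent of large $B$, since $f_0$ does not depend on a sufficiently negative variable. For $m=0$, $F$ is the GUE Tracy-Widom distribution.

**Theorem 2.** *For every smooth compactly supported $\varphi$ on $\mathbb R^{(m+1)^2}$, as $t\to\infty$,*

$$\mathbb E\,\varphi(\xi)=\int\varphi\,dF+O(t^{-2/3}).$$

Thus the whole correction of order $t^{-1/3}$ to the joint law is the shift in (17). For the narrow wedge it is the value $-0.577$ of [2]; see also [21]. It vanishes for the half-Brownian profile and is positive for $i+j\ge2$.

*Proof.* Put $\varepsilon=1/\gamma_t$ and $u_{ij}=\exp[t/24-(i+j)\gamma_{\rm E}-r_{ij}/\varepsilon]$. The left side of (5) is then the joint distribution function, at $r$, of the variables $\xi_{ij}+\varepsilon(\mathsf G_{ij}-\gamma_{\rm E})$, where the $\mathsf G_{ij}$ are independent standard Gumbel variables.

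We show that it equals $F(r)+O(\varepsilon^2)$, locally uniformly in $r$. The theorem follows by integrating against the mixed derivative of $\varphi$ and removing the centered Gumbel terms by Taylor's formula. From here on constants are independent of $\varepsilon$.

Rescale $z$ and $w$ by $\varepsilon$, and take the factor $\exp[\varepsilon(t/24-2m\gamma_{\rm E})\sum(z_\ell-w_\ell)]$ out of $\Phi_n$. Since $\log\Gamma(1+x)=-\gamma_{\rm E}x+O(x^2)$, each pair then carries (18) times $1+O(\varepsilon^2e^{CR})$.

What remains of $\Phi_n$ is $\mathbb Ef_\varepsilon(Y)$, with $Y=\varepsilon(\log g+\gamma_{\rm E})$. Here $f_\varepsilon$ is $f_0$ with each maximum of affine functions $L$ replaced by $\varepsilon\log\sum e^{L/\varepsilon}$. By the argument leading to (16), it suffices to prove

$$|\Phi_n^\infty|+\varepsilon^{-2}\,|\mathbb Ef_\varepsilon-\Phi_n^\infty|\le\Lambda^{C\Lambda}. \tag{19}$$

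A gamma variable of shape $\varepsilon a$ equals $g'e^{-x/\varepsilon}$ in law, where $g'$ has shape $1+\varepsilon a$ and $x$ is an independent exponential variable of rate $a$. So $Y=v-x$ with $v=\varepsilon(\log g'+\gamma_{\rm E})$. On our contours $\mathrm{Re}\,a$ is bounded. Each $v$ has a complex law of mass one, total variation at most $e^{C(1+|a|)}$, and mean $O(\varepsilon^2|a|)$.

Fix the $v$'s and take $B=C(1+\log n+\max v_+)$ with $C$ large, where $v_+=\max(v,0)$. The monomials of $A_\ell$ containing a variable with $\mathrm{Re}\,x\ge B-1$ then sum, in modulus, to less than half the constant term. So $f_\varepsilon$ is holomorphic in the corresponding discs in $g$, and is bounded by $e^{C\Lambda B}$.

Integrating its Taylor series term by term over $x>B$ continues the average to our complex rates. The constant term gives the atom in $\mathcal T_a$. The other terms gain a factor $e^{-1/\varepsilon}$ by Cauchy's estimate. With $\mathcal T$ the product of the $\mathcal T_a$, the $x$-average is therefore

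$$\mathcal Tf_\varepsilon(v)+O(e^{-1/\varepsilon}Q),\qquad Q=e^{C\Lambda B}.$$

Next, $0\le\varepsilon\log\sum e^{L/\varepsilon}-\max L\le\varepsilon\sum_{L\ne L'}e^{-|L-L'|/\varepsilon}$, where only finite $L,L'$ count. Distinct monomials differ in some variable, and integrating over it gains another factor $\varepsilon$. Thus $|\mathcal Tf_\varepsilon-\mathcal Tf_0|\le\varepsilon^2Q$.

Finally, $f_0$ is locally Lipschitz and $\partial_v\mathcal T_af_0=a(f_0-\mathcal T_af_0)$. So $\mathcal Tf_0$ has a locally Lipschitz gradient, and

$$\mathcal Tf_0(v)=\Phi_n^\infty+v\cdot\nabla\mathcal Tf_0(0)+O(|v|^2Q).$$

Both $\Phi_n^\infty$ and $\nabla\mathcal Tf_0(0)$ are bounded by $\Lambda^{C\Lambda}$. Now average over $v$. The linear term is at most $\varepsilon^2\Lambda^{C\Lambda}$ by the bound on the means. So are the error terms, because $v=\varepsilon(\log g'+\gamma_{\rm E})$ and $e^{\max v_+}\le C(1+\sum g')$. This proves (19). ∎

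***Conclusions.***—The exact one-point solution of the KPZ equation extends to the joint law of a matrix of heights of any size, at all times. The series converges because its $n$-th coefficient involves only $2mn$ gamma variables, although the underlying array has of order $n^2$. The approach to the long time limit is again governed by a shift.

For point values of the sheet, our result is a limit $\theta\to\infty$ of convergent series, with an error bound. We have not shown that this limit can be taken term by term.

### References

[1] M. Kardar, G. Parisi, and Y.-C. Zhang, Phys. Rev. Lett. **56**, 889 (1986).

[2] T. Sasamoto and H. Spohn, Phys. Rev. Lett. **104**, 230602 (2010).

[3] G. Amir, I. Corwin, and J. Quastel, Comm. Pure Appl. Math. **64**, 466 (2011).

[4] P. Calabrese, P. Le Doussal, and A. Rosso, EPL **90**, 20002 (2010); V. Dotsenko, EPL **90**, 20003 (2010).

[5] I. Corwin and J. Quastel, Ann. Probab. **41**, 1243 (2013); T. Imamura and T. Sasamoto, Phys. Rev. Lett. **108**, 190603 (2012); A. Borodin, I. Corwin, P. Ferrari, and B. Vető, Math. Phys. Anal. Geom. **18**, 20 (2015); P. Calabrese and P. Le Doussal, Phys. Rev. Lett. **106**, 250603 (2011).

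[6] A. Borodin, I. Corwin, and P. Ferrari, Comm. Pure Appl. Math. **67**, 1129 (2014).

[7] S. Prolhac and H. Spohn, J. Stat. Mech. P01031 (2011).

[8] V.-L. Nguyen and N. Zygouras, arXiv:1509.03515; E. Dimitrov, arXiv:2006.15934.

[9] A. Borodin and M. Wheeler, arXiv:2001.04913.

[10] A. Borodin, V. Gorin, and M. Wheeler, arXiv:1912.02957.

[11] X. Wu, arXiv:2301.00547.

[12] D. Dauvergne, J. Ortmann, and B. Virág, Acta Math. **229**, 201 (2022).

[13] D. Dauvergne and F. Syed, arXiv:2609.26902.

[14] T. Alberts, C. Janjigian, F. Rassoul-Agha, and T. Seppäläinen, arXiv:2208.11255.

[15] G. Lusztig, *Total positivity in reductive groups*, in Lie Theory and Geometry (Birkhäuser, 1994); R. Chhaibi, *Beta-gamma algebra identities and Lie-theoretic exponential functionals of Brownian motion*, Electron. J. Probab. **20** (2015).

[16] N. O'Connell, Ann. Probab. **40**, 437 (2012).

[17] M. Noumi and Y. Yamada, Adv. Stud. Pure Math. **40**, 371 (2004); N. O'Connell and J. Ortmann, *Tracy-Widom asymptotics for a random polymer model with gamma-distributed weights*, Electron. J. Probab. **20** (2015).

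[18] N. O'Connell, T. Seppäläinen, and N. Zygouras, Invent. Math. **197**, 361 (2014).

[19] A. Borodin, I. Corwin, and D. Remenik, Comm. Math. Phys. **324**, 215 (2013).

[20] M. Nica, *Intermediate disorder limits for multi-layer semi-discrete directed polymers*, Electron. J. Probab. **26** (2021).

[21] P. L. Ferrari and R. Frings, J. Stat. Phys. **144**, 1123 (2011).
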